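# Crystals at positive temperature for translation-invariant pair potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a stable radial pair potential in $\mathbb R^3$ whose ergodic equilibrium states, at every sufficiently low positive temperature, are all face-centred cubic crystals. The construction also gives triangular crystals in the plane, and quantum crystals of bosons or fermions. Without rotation invariance, we obtain any prescribed lattice, in any dimension, from an explicit integrable potential with power-law decay.

## 1. Introduction

The crystal problem asks whether identical particles in the continuum, interacting through a translation-invariant pair potential, can have periodic Gibbs states that are not translation invariant; see [BL]. The best previous results known to me are the following.

* **Zero temperature.** Crystalline ground states are known for suitable potentials in the plane [Th], in three dimensions with a three-body term [FT], and for band-limited potentials [Su]. Planar Wigner crystallization was recently announced in [MS].
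* **Positive temperature.** Translation symmetry breaking is known for one-dimensional and quasi-one-dimensional jellium [Ku, BrL, AJJ] and for one-dimensional Riesz gases with growing potentials [DD]. Results on solids in higher dimensions use a built-in lattice [GT, BHW] or specially shaped interlocking molecules [BLRW]. In the plane, sufficiently fast decay of the potential excludes crystals [FP, Ri].
* **Other phase transitions.** Israel's convexity method [Is] gives summable interactions with long-range order, non-constructively and at a prescribed temperature. The preprints [OA] construct radial potentials in $\mathbb R^3$ whose free energy is singular at one temperature. They do not establish crystalline order.

We answer the existence question affirmatively in Theorems 1–3. To my knowledge, these are the first proofs of positive-temperature crystallization, classical or quantum, for an isotropic pair potential in dimension $d\ge2$. Theorem 3 appears to be the first such result for an integrable potential with power-law decay.

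The potentials are designed for the purpose and have infinite range. The radial potential has a bounded continuous Fourier transform and an ordinary thermodynamic limit, but I do not obtain absolute integrability for it. The integrable potential is not radial. Nothing is claimed for Lennard-Jones or finite-range interactions.

**Method.** We start from the two conditions of Komech and Kopylova [KK]. Their *Jellium condition* makes a Fourier transform vanish on the reciprocal lattice, so that the energy is a sum of nonnegative terms, all zero on the crystal. (A related device appears in [Su].) Their *Wiener condition* ensures that each Bloch fibre $q+\Gamma^*$ still detects every non-rigid displacement.

We superpose Jellium-type potentials on widely separated scales, in the tradition of [Dy, Is, OA]. This confines most of the diffraction to sharp spheres. The main step, Proposition 7, is a nonlinear version of the Wiener argument. It shows that such a powder pattern, together with local order, forces a single crystal.

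## 2. Setting and results

Fix a lattice $\Gamma\subset\mathbb R^d$ with minimal distance $1$ and density $\rho_0$. Let $k_1,\dots,k_d$ be a basis of $\Gamma^*=\{k:k\cdot\Gamma\subset\mathbb Z\}$. Put $\chi_\xi(y)=e^{-2\pi i\xi\cdot y}$ and $\hat u(\xi)=\int u\chi_\xi$.

**States.** Let $\Omega$ be the set of configurations $\omega\subset\mathbb R^d$ with mutual distances at least $1/2$, viewed as counting measures. It is compact in the vague topology. Let $\mathcal P$ be the compact set of translation-invariant probability measures on $\Omega$.

For $P\in\mathcal P$, let $\rho(P)$ be the density. The diffraction measure $S_P$ is defined by $\mathbb E|u*\omega(0)|^2=\int|\hat u|^2dS_P$. By the ergodic theorem, the limit
$$A_\xi(\omega)=\lim_{R\to\infty}|B_R|^{-1}\sum_{y\in\omega\cap B_R}\chi_\xi(y)$$
exists almost surely, and $\mathbb E|A_\xi|^2=S_P(\{\xi\})$.

**Potentials.** The pair potential is $+\infty$ for $|x|<1/2$ and equals a real even function $v$ otherwise. The energy and the energy density are
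$$U_v(\omega)=\tfrac12\sum_{x,y\in\omega}v(x-y),\qquad e_v(P)=\tfrac12\int\hat v\,dS_P .$$
The diagonal terms only shift the chemical potential.

Let $\hat\zeta=(1+|\xi|^2)^{-d-1}$. Both $\zeta$ and $\nabla\zeta$ are bounded and decay exponentially. Call $v$ *admissible* if $\hat v/\hat\zeta^2$ is continuous and vanishes at infinity, and put $\|v\|=\sup|\hat v|/\hat\zeta^2$. Smooth compactly supported potentials are dense in this norm.

Write $v=\zeta*K*\zeta$, where $K$ is an $L^2$ multiplier of norm $\|v\|$. Since $\zeta*\omega$ is uniformly bounded, Cauchy–Schwarz gives
$$|U_v(\omega)|\le C\|v\|\,\#\omega,\qquad |e_v(P)|\le C\|v\|,\tag{1}$$
$$|e_v(P)-e_v(P')|\le C\|v\|\big(\mathbb E|\zeta*(\omega-\omega')(0)|^2\big)^{1/2},\tag{2}$$
$$\mathbb E\sup_\Lambda|v*\omega|\le C_\Lambda\|v\|.\tag{3}$$
In (2), $(\omega,\omega')$ is any stationary coupling of $P$ and $P'$. In (3), $v$ is Schwartz and $\Lambda$ is bounded. By (1) and density, $e_v$ is continuous on $\mathcal P$.

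**Equilibrium.** Let $H$ denote relative entropy and $\Pi$ the unit Poisson process. The specific entropy $I(P)=\lim|\Lambda|^{-1}H(P_\Lambda|\Pi_\Lambda)$ is affine and lower semicontinuous, and the limit is also a supremum [GZ]. An *equilibrium state* is a minimizer on $\mathcal P$ of
$$F_v(P)=e_v(P)-\mu\rho(P)+T\,I(P).$$
Minimizers exist, and almost all their ergodic components are minimizers. For finite-range $v$, $\min F_v$ is the limit of $-T|\Lambda|^{-1}\log Z_\Lambda$, where $Z_\Lambda$ is the grand canonical partition function [Ge]. By (1), the same holds for every admissible $v$.

Our potentials are series $v=\sum v_j$ of Schwartz functions with $\sum\|v_j\|<\infty$. By (3), the field $v*\omega:=\sum v_j*\omega$ converges locally uniformly, almost surely under every $P\in\mathcal P$. The set where it converges is invariant under translations and finite modifications. A *Gibbs measure* is a measure carried by this set that satisfies the usual DLR equations with this field. In Theorem 3 the field is an ordinary absolutely convergent sum.

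**Definition.** Let $Q\in O(d)$. A state $P$ is a *$\delta$-crystal with lattice $Q\Gamma$* if it is the uniform average of the translates of a measure $P^\circ$ such that:

1. $P^\circ$ is $Q\Gamma$-invariant, and its translates by distinct elements of $\mathbb R^d/Q\Gamma$ are mutually singular;
2. with $P^\circ$-probability at least $1-\delta$, the Voronoi cell of any given site of $Q\Gamma$ contains exactly one particle, which lies within $\delta$ of the site;
3. $S_P(\{Qk_i\})\ge\rho_0^2-\delta$ for $i=1,\dots,d$.

**Theorem 1 (isotropic crystals).** *Let $\Gamma$ be the triangular lattice ($d=2$) or the face-centred cubic lattice ($d=3$). There is a smooth radial admissible $v$, with $v(x)=o(|x|^{-(d+1)/2})$, having the following property. For every $\delta>0$ there is $T_0>0$ such that, whenever $0<T\le T_0$ and $|\mu-\rho_0|\le T_0$, every ergodic equilibrium state is a $\delta$-crystal with a lattice congruent to $\Gamma$. The periodic measure $P^\circ$ is a Gibbs measure.*

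For quantum particles in a cube $\Lambda$, let $\mathsf H=\hbar^2\mathsf K+U_v-\mu N$ on bosonic or fermionic Fock space. Here $\mathsf K=-\sum\Delta_{x_i}$, with Dirichlet conditions at the walls and the hard cores. Take the Gibbs state, or a ground state if $T=0$. Let $\omega$ be the particle positions, and let $x$ be uniform in $\Lambda$. A *quantum equilibrium state* is a limit point of the law of $\omega-x$ as $\Lambda\uparrow\mathbb R^d$.

**Theorem 2 (quantum crystals).** *The potential in Theorem 1 can be chosen so that the following also holds, for both statistics. For every $\delta>0$ there is $\hbar_0>0$ such that, if $0<\hbar\le\hbar_0$, $0\le T\le\hbar^2$ and $|\mu-\rho_0|\le\hbar$, then in the ergodic decomposition of every quantum equilibrium state the $\delta$-crystals have weight at least $1-\delta$.*

**Theorem 3 (integrable potentials).** *Let $d\ge1$, let $\Gamma$ be any lattice, and let $0<s<1/4$. The explicit potential of Section 6 satisfies $|v(x)|\le C(1+|x|)^{-d-s}$. It has the crystallization property of Theorem 1, with lattice $\Gamma$ itself.*

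## 3. Preliminaries

**Lemma 4.** *For $T>0$, every equilibrium state is a Gibbs measure.*

*Proof.* We adapt the Lanford–Ruelle argument [LR]. Fix a cube $\Lambda$ and a potential $v'\in C_c^\infty$ with $\|v-v'\|\le\varepsilon$. Let $\gamma$ and $\gamma'$ be the Gibbs kernels of $v$ and $v'$ in $\Lambda$. Choose $\Delta=[-M/2,M/2)^d$ containing every point that interacts with $\Lambda$ through $v'$ or the hard core.

Draw $\omega$ from the minimizer $P$. Obtain $\omega'$ by resampling the cubes $\Lambda+Mz$, $z\in\mathbb Z^d$, independently with $\gamma'$. After a common uniform translation the pair is stationary. Let $P'$ be the law of $\omega'$.

In a cube $B$ made of $n^d$ translates of $\Delta$, the resampling kernel $\mathcal K$ is a conditional distribution of the finite-volume Gibbs measure of $v'$. By the chain rule, resampling lowers the free energy in $B$ by $T\,H(P_B|P_B\mathcal K)$. Since $\mathcal K$ is a product kernel, superadditivity and convexity bound this entropy below by $n^dH(P_\Delta|P_\Delta\gamma')$. Hence
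$$F_{v'}(P')\le F_{v'}(P)-TM^{-d}H(P_\Delta|P_\Delta\gamma').$$

For Schwartz $u$, expand $e_u(P')-e_u(P)$ in $\omega'-\omega$. By (3), the linear term is at most $C_\Lambda\|u\|M^{-d}$ in absolute value. So is the quadratic term, because $\mathbb E|\zeta*(\omega'-\omega)(0)|^2\le C_\Lambda M^{-d}$. By density the bound extends to $u=v-v'$.

Minimality of $P$ now gives $H(P_\Delta|P_\Delta\gamma')\le C_\Lambda\varepsilon/T$ for all large $M$. By Pinsker's inequality, $\|P-P\gamma'\|_{TV}\to0$ as $\varepsilon\to0$. By (3), $P\gamma'\to P\gamma$. Thus $P=P\gamma$. ∎

**Lemma 5.** *For every $\delta>0$ there is $\varepsilon>0$ with the following property. If $P$ is ergodic, $|\rho(P)-\rho_0|\le\varepsilon$, and $S_P(\{Qk_i\})\ge\rho_0^2-\varepsilon$ for all $i$, then $P$ is a $\delta$-crystal with lattice $Q\Gamma$. If $P$ is Gibbs, so is $P^\circ$.*

*Proof.* By ergodicity, $|A_{Qk_i}|^2=S_P(\{Qk_i\})$ almost surely. Define $a(\omega)\in\mathbb R^d/Q\Gamma$ by $\chi_{Qk_i}(a)=A_{Qk_i}/|A_{Qk_i}|$. Then $a$ is tail measurable and $a(\omega+x)=a(\omega)+x$, so $a$ is uniformly distributed.

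Let $P_b$ be the conditional law given $a=b$. Conditioning on a tail variable preserves the DLR equations. By Fubini we may choose a typical $b$ such that the translate of $P_b$ by $x$ is $P_{b+x}$, both for almost every $x$ and for every $x\in Q\Gamma$. Let $P^\circ$ be the translate of $P_b$ by $-b$. Its translates average to $P$, and property 1 holds because $a=0$ under $P^\circ$.

Under $P^\circ$, the sum over particles of $\sum_i(1-\cos 2\pi Qk_i\cdot y)$ has spatial density
$$\sum_i\big(\rho(P)-|A_{Qk_i}|\big)\le C\varepsilon.$$
The summand is at least $c\operatorname{dist}(y,Q\Gamma)^2$. So the expected number of particles in a Voronoi cell farther than $\delta$ from its site is at most $C\varepsilon/\delta^2$. The expected total number in the cell is $\rho(P)/\rho_0$. A ball of radius $\delta<1/4$ holds at most one particle, so property 2 follows. ∎

### Jellium-type potentials

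Choose $\psi\in C_c^\infty$ radial and radially nonincreasing, with $\psi(0)=1$ and $\operatorname{supp}\psi\cap\Gamma^*=\{0\}$. Put $v_0=g+\check\psi$, where $g$ and a compact set $\mathcal C\subset\Omega$ are chosen as follows.

* For Theorems 1 and 2, $g(x)=e^{-|x|^2}\sin^2(\pi|x|^2)$, and $\mathcal C$ consists of all congruent copies of $\Gamma$.
* For Theorem 3, $g(x)=e^{-|x|^2}\sum_i\sin^2(\pi k_i\cdot x)$, and $\mathcal C$ consists of all translates of $\Gamma$.

In both cases $g$ vanishes on $\Gamma$. Define the continuous affine functional
$$\mathcal E(P)=e_{v_0}(P)-\rho_0\rho(P)+\tfrac12\rho_0^2=e_g(P)+\tfrac12\mathbb E(A_0-\rho_0)^2+\tfrac12\int_{\xi\ne0}\psi\,dS_P\ \ge0 .$$

Let $\mathcal J$ be the set of admissible $w$ satisfying the Jellium condition
$$\hat w\ge0,\qquad \hat w=0\text{ on }\Gamma^*,$$
and $\|w\|\le C_0$, where $C_0$ is fixed large enough to cover the potentials below. We always take $v=v_0+w$.

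The uniformly translated lattice $P_\Gamma$ has diffraction $\rho_0^2\sum_{k\in\Gamma^*}\delta_k$. Hence $\mathcal E(P_\Gamma)=e_w(P_\Gamma)=0$ for $w\in\mathcal J$.

Write $f(w)=\min F_{v_0+w}$, a function of $(T,\mu)\in\Theta=[0,1]\times[\rho_0-1,\rho_0+1]$. At $T=0$ the entropy term is omitted.

**Lemma 6.**

*(a) If $\mathcal E(P)=0$, then $P(\mathcal C)=1$.*

*(b) The functions $f(w)$, $w\in\mathcal J$, are equicontinuous on $\Theta$.*

*(c) As $(T,\mu)\to(0,\rho_0)$, we have $\mathcal E(P)+e_w(P)\to0$, uniformly over equilibrium states.*

*Proof.* (a) Almost surely $\omega$ has density $\rho_0$ and $g$ vanishes on $\omega-\omega$. In the second case this puts $\omega$ inside a translate of $\Gamma$.

In the first case all squared distances are integers. By polarization, every element of the group generated by $\omega-\omega$ has integer squared length. This group is therefore a lattice with minimal distance at least $1$ and density at least $\rho_0$. The densest lattice packing in dimensions 2 and 3 is unique (Lagrange, Gauss; see [CS]), so the group is congruent to $\Gamma$.

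In both cases the vacant sites form a stationary point process of density zero. Hence there are none.

(b) Given $P$, cut space into cubes of large side $\ell$ with a uniformly shifted grid. Delete the particles within distance $1$ of the faces. Dilate the contents of each cube about its centre by $1+\ell^{-2}$. Then move each particle independently and uniformly in a ball of radius $\ell^{-2}/4$.

The hard core is preserved. By convexity of relative entropy, the resulting state satisfies $I(P')\le C\log\ell$. Its density differs from that of $P$ by $O(1/\ell)$, and by (2) its energy differs by $O(\ell^{-1/2})$. Thus
$$0\le f(w)(T,\mu)-f(w)(0,\mu)\le C(\ell^{-1/2}+T\log\ell).$$
Since $f(w)$ is concave and nondecreasing in $T$, and uniformly Lipschitz in $\mu$, (b) follows.

(c) We have $\mathcal E(P)+e_w(P)\le f(w)+\frac12\rho_0^2+C|\mu-\rho_0|$, and $f(w)(0,\rho_0)=-\frac12\rho_0^2$. Now apply (b). ∎

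## 4. A sharp powder pattern forces a single crystal

In this section and the next, $\Gamma$ is triangular or face-centred cubic. In both cases $\Gamma^*$ lies in the union of spheres $\mathcal Z=\{\xi:6|\xi|^2\in\mathbb Z\}$. The diffraction away from these spheres is measured by
$$D(P)=\int_{\mathbb R^d\setminus\mathcal Z}e^{-|\xi|^2}dS_P .$$

**Proposition 7.** *For every $\delta>0$ there is $\varepsilon>0$ such that every ergodic $P$ with $\mathcal E(P)+D(P)\le\varepsilon$ is a $\delta$-crystal.*

*Proof.* It suffices to consider ergodic states $P_n$ with $\mathcal E(P_n)+D(P_n)\to0$, and to verify the hypotheses of Lemma 5 for large $n$. Clearly $\rho(P_n)\to\rho_0$.

**Step 1: configurations that are good on all scales.** Fix a rotation-invariant metric on $\Omega$. By Lemma 6(a) and compactness, $\mathbb E_n\operatorname{dist}(\omega,\mathcal C)\to0$.

For each length $r>0$ of a vector of $\Gamma^*$, choose a radial $\hat\beta_r\in C_c^\infty$ that equals $1$ near the sphere $|\xi|=r$ and whose support meets $\mathcal Z$ only in that sphere. Put $u_r=\beta_r*\omega$. Let $\tilde u_r$ be the spectral projection of this stationary field onto the sphere. Then
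$$(\Delta+4\pi^2r^2)\tilde u_r=0\quad\text{a.s.},\qquad \mathbb E_n|u_r-\tilde u_r|^2\le C_rD(P_n).$$

Choose $c_r>0$ with $\sum c_rC_r<\infty$. By Wiener's maximal ergodic inequality, there are $\varepsilon_n\to0$ and configurations $\omega_n$, generic for $P_n$ in the sense of the ergodic theorem, with
$$\sup_{R>0}\frac1{|B_R|}\int_{B_R}\Big(\operatorname{dist}(\omega_n-x,\mathcal C)+\sum_rc_r|u_r-\tilde u_r|^2(x)\Big)dx\le\varepsilon_n.\tag{4}$$
Define
$$X_n(R)=\min_{\sigma\in\mathcal C}|B_R|^{-1}\sum_{y\in\omega_n\cap B_R}\operatorname{dist}(y,\sigma)^2 .$$
By (4), $X_n(R)\to0$ for each fixed $R$. Steps 2–7 prove the following.

> **Claim.** There is $\delta_0>0$ such that, along any subsequence, if $R_n\to\infty$ and $X_n(R_n)\le\delta_0$, then $X_n(2R_n)\to0$.

In proving it we may pass to further subsequences. We may also rotate $\omega_n$ so that the optimal $\sigma$ in $X_n(R_n)$ is a translate of $\Gamma$.

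**Step 2: the large-scale limit.** Along a subsequence,
$$(\rho_0R_n^d)^{-1}\sum_{z\in\Gamma}\delta_{(z/R_n,\ \omega_n-z)}\longrightarrow dx\,\pi_x(d\sigma)$$
vaguely on $\mathbb R^d\times\Omega$. By (4), $\pi_x(\mathcal C)=1$ for almost every $x$.

Let $\mathbb T=\mathbb R^d/\Gamma$. By Weyl's theorem, the points of $\sigma\in\mathcal C$ equidistribute in $\mathbb T$ according to the Haar measure $m_\sigma$ of a coset of a closed subgroup. Put
$$\nu_x=\int m_\sigma\,\pi_x(d\sigma),\qquad V_x(\varphi)=\int|m_\sigma(\varphi)-\nu_x(\varphi)|^2\,\pi_x(d\sigma).$$

Take an even Schwartz function $\eta\ge0$ with $\int\eta=1$ and $\operatorname{supp}\hat\eta\subset B_1$. Put $\eta_\ell=\ell^{-d}\eta(\cdot/\ell)$. For $\varphi\in C(\mathbb T)$ let
$$G_\varphi(x)=\rho_0^{-1}\sum_{y\in\omega_n}\eta_\ell(R_nx-y)\varphi(y).$$
This function is uniformly bounded and varies by $O(1/\ell)$ on each cell of $\Gamma/R_n$. Its value at $z/R_n$ is a continuous function of $\sigma=\omega_n-z$. For $\sigma\in\mathcal C$, that function tends to $m_\sigma(\varphi)$ as $\ell\to\infty$.

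A diagonal argument therefore gives $\ell=\ell_n\to\infty$, with $\ell_n/R_n\to0$, such that for every $\varphi$,
$$G_\varphi\rightharpoonup\nu_x(\varphi),\qquad |G_\varphi-\nu_x(\varphi)|^2\rightharpoonup V_x(\varphi)\tag{5}$$
weakly-$*$ in $L^\infty$. The first limit also gives
$$(\rho_0R_n^d)^{-1}\sum_{y\in\omega_n}\delta_{(y/R_n,\ y\bmod\Gamma)}\longrightarrow dx\,\nu_x.\tag{6}$$

**Step 3: transport equations.** Fix $k\in\Gamma^*\setminus\{0\}$ and let $r=|k|$. For large $n$, the function $G_{\chi_k}$, written in the unscaled variable, equals $G=\rho_0^{-1}\eta_\ell*(\chi_ku_r)$. Put $\tilde G=\rho_0^{-1}\eta_\ell*(\chi_k\tilde u_r)$. The Helmholtz equation gives $\Delta\tilde G+4\pi i\,k\cdot\nabla\tilde G=0$, so
$$k\cdot\nabla G=\operatorname{div}\Big(k(G-\tilde G)-\frac{\nabla\tilde G}{4\pi i}\Big).$$

By (4) and the rapid decay of $\eta$, both $G-\tilde G$ and its gradient tend to zero in mean square on $B_{MR_n}$, for every fixed $M$. Also $\nabla G=O(1/\ell)$. Rescaling gives
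$$k\cdot\nabla G_{\chi_k}=\operatorname{div}b_n,\qquad b_n\to0\text{ in }L^2_{\rm loc}.\tag{7}$$
In particular, $a_k(x):=\nu_x(\chi_k)$ is invariant under translations parallel to $k$.

**Step 4: a Wiener-type inequality.** For $\varphi=\sum_{k\in\Gamma^*}\varphi_k\chi_k$ with $\sum|\varphi_k|<\infty$, put $\mathcal N(\varphi)=\sup_E\sum_{k\in E}|\varphi_k|$, where $E$ ranges over hyperplanes through $0$. We claim that for almost every $x$ and all such $\varphi$,
$$V_x(\varphi)\le\mathcal N(\varphi)\sum_k|\varphi_k|\,V_x(\chi_k).\tag{8}$$

The proof uses the frequency localization of compensated compactness [Ta]. Let $\varphi$ be a trigonometric polynomial, let $\alpha\in C_c^\infty$ be real, and put $h_k=\alpha(G_{\chi_k}-a_k)$. Then $h_k\rightharpoonup0$ in $L^2$, so $\hat h_k\to0$ in $L^2_{\rm loc}$. By (7) and Rellich's theorem, $k\cdot\nabla h_k\to0$ in $H^{-1}$. Consequently, for every $\tau>0$, $\hat h_k\to0$ in $L^2$ outside the cone
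$$K_k=\{q:|k\cdot q|\le\tau|q|\}.$$

Only finitely many $k$ occur. So for small $\tau$, and each $q\ne0$, the vectors $k$ with $q\in K_k$ lie in a hyperplane. Cauchy–Schwarz gives
$$\Big|\sum_k\varphi_k1_{K_k}(q)\hat h_k(q)\Big|^2\le\mathcal N(\varphi)\sum_k|\varphi_k||\hat h_k(q)|^2 .$$
Integrate in $q$ and use Plancherel and (5). This proves (8) integrated against $\alpha^2$, and hence almost everywhere. Using a countable dense set of coefficient sequences in $\ell^1$, we obtain it for all $\varphi$ simultaneously.

**Step 5: a concentrated $\nu_x$ is a point mass.** For a large number $p$, fixed below, set
$$d_p(\theta,\theta')=\min\big(1,\,p\operatorname{dist}_{\mathbb T}(\theta,\theta')\big),\qquad Y(x)=\min_{\theta_0\in\mathbb T}\int d_p(\theta,\theta_0)^2\,\nu_x(d\theta).$$
Fix $x$ satisfying (8), and a minimizer $\theta_0$.

Choose $\phi\in C_c^\infty(B_2)$ with $0\le\phi\le1$ and $\phi=1$ on $B_1$. Put $\Phi(t)=(\phi(t),t\phi(t))\in\mathbb R^{d+1}$. Then
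$$|\Phi(t)-\Phi(t')|\ge c\min(1,|t-t'|)\qquad(|t'|\le\tfrac12).\tag{9}$$
This is immediate for $|t|\le1$, and follows by compactness for $|t|\ge1$.

Let $\varphi(\theta)=\Phi(p(\theta-\theta_0))$, a vector-valued function on $\mathbb T$. Its coefficients satisfy $|\varphi_k|\le Cp^{-d}(1+|k|/p)^{-d-3}$. The points of $\Gamma^*$ in any hyperplane are uniformly separated, so $\mathcal N(\varphi)\le C/p$. Moreover,
$$V_x(\chi_k)\le\int|\chi_k-\chi_k(\theta_0)|^2d\nu_x\le C(1+|k|/p)^2Y.$$
Applying (8) to each component gives
$$V_x(\varphi)\le CY/p.\tag{10}$$

We next prove a lower bound. Every nontrivial subgroup of $\mathbb T$ has an element at distance at least $c_\Gamma>0$ from $0$. So for large $p$, an $m_\sigma$ that is not a point mass gives mass at most $1/2$ to every ball of radius $2/p$.

Call $\sigma'$ *central* if $m_{\sigma'}=\delta_{\theta'}$ with $d_p(\theta',\theta_0)\le1/2$. Every non-central $\sigma$ has $\int d_p(\cdot,\theta_0)^2dm_\sigma\ge1/4$. Hence the central configurations have $\pi_x$-probability at least $1-4Y$.

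For central $\sigma'$ and any $\sigma\in\mathcal C$,
$$|m_\sigma(\varphi)-m_{\sigma'}(\varphi)|^2\ge c\int d_p(\theta,\theta')^2\,m_\sigma(d\theta).$$
If $m_\sigma$ is a point mass, this follows from (9). Otherwise the first components differ by at least $1/2$. Integrating in $\sigma$ and $\sigma'$, and using the minimum in the definition of $Y$, we get
$$2V_x(\varphi)\ge c(1-4Y)Y.\tag{11}$$

The constants in (10) and (11) do not depend on $p$. Fix $p$ so large that these two bounds force $Y=0$ whenever $Y\le1/8$, and set $\delta_0=\rho_0/(32p^2)$.

By (6) and $X_n(R_n)\le\delta_0$, the mean of $Y$ on $B_1$ is at most $1/32$. Therefore the set $W=\{x:\nu_x\text{ is not a point mass}\}$ satisfies
$$|W\cap B_1|\le|B_1|/4.\tag{12}$$

**Step 6: $W$ is null.** The set $W_k=\{|a_k|<1\}\subset W$ is invariant under translations parallel to $k$. For $x\in W$, the set $\{k:|a_k(x)|=1\}$ is a proper subgroup of $\Gamma^*$, so it has density at most $1/2$ in $\Gamma^*$.

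Let $W'\subset W$ be bounded and let $B$ be any ball. For $t>0$,
$$\int_{W'}1_{W_k}(x)\,dx\le\int_{W'}1_W(x+k/t)\,dx.$$
Average over $k\in\Gamma^*\cap tB$ and let $t\to\infty$. Fatou's lemma applies on the left. The right side is a Riemann sum of a continuous function. We obtain
$$\tfrac12|W'|\le\int_{W'}\frac{|W\cap(x+B)|}{|B|}\,dx.$$

If $|W|>0$, choose $W'$ of positive measure inside a very small ball around some point $x_0$, and take $B=B_1-x_0$. This contradicts (12).

**Step 7: the displacement is rigid.** We now have $\nu_x=\delta_{\theta(x)}$ almost everywhere, so $|a_k|=1$ and $a_{k+l}=a_ka_l$.

Write $\partial_ha=a(\cdot+h)/a$. For $k,l\in\Gamma^*$ and $t\in\mathbb R$, Step 3 and the identity $a_k=a_{k+l}/a_l$ give $\partial_{tl}\partial_{t(k+l)}a_k=1$. Since $a_k$ is invariant along $k$, this says that $\partial_h\partial_ha_k=1$ for $h=tl$. Such $h$ are dense, and translations are continuous in $L^2_{\rm loc}$, so the identity holds for all $h$. Thus
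$$a_k(y)a_k(z)=a_k\big(\tfrac{y+z}2\big)^2\quad\text{for a.e. }(y,z).$$

Integrating against a test function of $z$ that is not orthogonal to $a_k$ shows that $a_k$ is smooth. Its phase then satisfies Jensen's equation, so it is affine. Hence $\theta(x)=a+\mathsf Ax\bmod\Gamma$ for some vector $a$ and matrix $\mathsf A$. Step 3 gives $k\cdot\mathsf Ak=0$ for all $k\in\Gamma^*$, so $\mathsf A$ is antisymmetric.

By (6),
$$R_n^{-d}\sum_{y\in\omega_n\cap B_{2R_n}}\operatorname{dist}(y-\mathsf Ay/R_n,\ \Gamma+a)^2\to0.$$
On this ball, $y-\mathsf Ay/R_n=e^{-\mathsf A/R_n}y+O(1/R_n)$. Testing with $e^{\mathsf A/R_n}(\Gamma+a)\in\mathcal C$ gives $X_n(2R_n)\to0$. The Claim is proved.

**Step 8: Bragg peaks.** We have $x_n:=\sup_{j\ge0}X_n(2^j)\to0$. Otherwise, for some $\delta'\in(0,\delta_0]$ and infinitely many $n$, there is a first $j_n$ with $X_n(2^{j_n})>\delta'$. Step 1 gives $j_n\to\infty$, and $R_n=2^{j_n-1}$ contradicts the Claim.

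Now fix a large $n$. Let $Q_j$ be the orientation of an optimal lattice for $X_n(2^j)$, and pass to a subsequence with $Q_j\to Q$. Then
$$\liminf_j\Big||B_{2^j}|^{-1}\sum_{y\in\omega_n\cap B_{2^j}}\chi_{Q_jk_i}(y)\Big|\ge\rho(P_n)-Cx_n.$$
For fixed $\ell$, the expression inside the modulus differs by $o(1)$ from the mean of $\eta_\ell*(\chi_{Q_jk_i}\omega_n)$ over $B_{2^j}$. The modulus of this function converges uniformly to $|\eta_\ell*(\chi_{Qk_i}\omega_n)|$. Cauchy–Schwarz and genericity of $\omega_n$ give
$$(\rho(P_n)-Cx_n)^2\le\int|\hat\eta(\ell(\xi-Qk_i))|^2dS_{P_n}(\xi).$$
As $\ell\to\infty$, the right side tends to $S_{P_n}(\{Qk_i\})$. Lemma 5 completes the proof. ∎

## 5. Proof of Theorems 1 and 2

### 5.1 The quantum free energy

Let $f(w)$ now also denote the limit of
$$|\Lambda|^{-1}\min_\gamma\big(\operatorname{Tr}\mathsf H\gamma-T\mathsf S(\gamma)\big),$$
where $\gamma$ ranges over density matrices and $\mathsf S$ is the von Neumann entropy. For finite-range potentials the limit exists by the usual subadditivity argument [Ru, Ch. 3]. By (1) it exists for all admissible potentials. Also by (1), along a sequence defining a quantum equilibrium state $P$, we have $|\Lambda|^{-1}\langle U_u\rangle\to e_u(P)$ for every admissible $u$.

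We prove the analogues of Lemma 6(b) and (c) on the compact set
$$\Theta_q=\{0\le\hbar\le1,\ 0\le T\le\hbar^2,\ |\mu-\rho_0|\le\hbar\},$$
with $f(w):=-\frac12\rho_0^2$ at $\hbar=0$.

Comparison with the ideal gas gives $\operatorname{Tr}e^{-\mathsf K/2-N}\le e^{C|\Lambda|}$. The hard core gives $N\le C|\Lambda|$. Hence every state satisfies
$$0\le\mathsf S\le\tfrac12\langle\mathsf K\rangle+C|\Lambda|.\tag{13}$$
Comparing a minimizer with the vacuum and using (13), we find that $\langle\mathsf K\rangle$ and $\mathsf S$ are at most $C|\Lambda|/\hbar^2$. So the functions $f(w)$, $w\in\mathcal J$, are uniformly Lipschitz wherever $\hbar$ is bounded below.

By (13) again, a quantum equilibrium state satisfies $f(w)\ge e_v(P)-\mu\rho(P)-C\hbar^2$.

For an upper bound, use the symmetrized or antisymmetrized product of bumps of radius $\sqrt\hbar/8$ at the sites of $\Gamma$. Its kinetic energy density is $O(\hbar)$. By the finite-volume form of (2), its potential energy density is within $O(\sqrt\hbar)$ of that of the lattice. Therefore
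$$\mathcal E(P)+e_w(P)-C\hbar\le f(w)+\tfrac12\rho_0^2\le C\sqrt\hbar.\tag{14}$$
This gives equicontinuity at $\hbar=0$, and shows that $\mathcal E(P)+e_w(P)\to0$ as $\hbar\to0$.

In both the classical and quantum cases, $f(w)$ is nondecreasing in $\hat w$ and Lipschitz for $\|\cdot\|$. Using minimizers for $w$ as trial states for $w'$ shows that every equilibrium state $P$ for $w$ satisfies
$$e_{w-w'}(P)\le f(w)-f(w').\tag{15}$$

### 5.2 The radial potential

Define radial Schwartz functions $w_m\in\mathcal J$ by
$$\hat w_m(\xi)=e^{-|\xi|^2}\big(1-\cos^{2m}(6\pi|\xi|^2)\big).$$
The quantities $D_m(P)=\int\hat w_m\,dS_P$ increase to $D(P)$. Our potential is
$$v=v_0+w,\qquad w=\sum_{j\ge1}2^{-j}w_{m_j},$$
with $m_1<m_2<\cdots$ chosen as follows.

Given $m_1,\dots,m_{j-1}$, put
$$w^{j,m}=\sum_{i<j}2^{-i}w_{m_i}+2^{1-j}w_m.$$
The functions $f(w^{j,m})$ are bounded, nondecreasing in $m$, and equicontinuous. They therefore converge uniformly to a limit $f_j$, on $\Theta$ and on $\Theta_q$ for both statistics. Choose $m_j>m_{j-1}$ so that $f_j-f(w^{j,m_j})\le4^{-j}$ on all three parameter sets.

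For $N>j$ we have $\hat w\le\hat w^{j,m_N}+2^{-N}e^{-|\xi|^2}$. Letting $N\to\infty$ gives $f(w)\le f_j$. Moreover,
$$w-w^{j,m_j}=\sum_{i>j}2^{-i}(w_{m_i}-w_{m_j}).$$
So (15) gives, for every classical or quantum equilibrium state,
$$2^{-j-1}\big(D_{m_{j+1}}(P)-D_{m_j}(P)\big)\le f(w)-f(w^{j,m_j})\le4^{-j}.$$

Sum these increments and use $D_{m_j}\le2^{j+1}e_w$. For every $j\ge1$ we obtain
$$D(P)\le2^{j+1}e_w(P)+2^{2-j}.$$
By Lemma 6(c), or by (14), it follows that $\mathcal E(P)+D(P)\to0$ uniformly as $(T,\mu)\to(0,\rho_0)$, or as $\hbar\to0$.

In the classical case, Proposition 7 shows that every ergodic equilibrium state is a $\delta$-crystal. Lemmas 4 and 5 show that $P^\circ$ is Gibbs.

In the quantum case, $\mathcal E(P)+D(P)$ is the average of the same nonnegative quantity over the ergodic components of $P$. Markov's inequality and Proposition 7 give Theorem 2.

It remains to prove the decay of $v$. Write $\hat w_m(\xi)=\phi_m(|\xi|)$, so that $\hat w_m=-\int_0^\infty\phi_m'(r)1_{B_r}\,dr$. The standard Bessel bound is
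$$|\widehat{1_{B_r}}(x)|\le Cr^{(d-1)/2}|x|^{-(d+1)/2}.$$
The variation of $\cos^{2m}$ over one period is $2$ for every $m$. Hence $\int|\phi_m'|r^{(d-1)/2}dr\le C$, and $|w_m(x)|\le C|x|^{-(d+1)/2}$ uniformly in $m$. Each $w_m$ is Schwartz, so dominated convergence gives $v(x)=o(|x|^{-(d+1)/2})$. Finally, $v$ is smooth because $\hat v$ decays rapidly. ∎

## 6. Proof of Theorem 3

Put $R_n=2^{n^2}$ and $\lambda_n=R_n^{-s}$. Define
$$v=v_0+\sum_{n\ge1}\lambda_nw_n,\qquad w_n(x)=2\big(\check\psi(x)-R_n^{-d}\check\psi(x/R_n)\big)\sum_{i=1}^d\cos(2\pi k_i\cdot x).$$
Summing over scales gives $|v(x)|\le C(1+|x|)^{-d-s}$. Also,
$$\hat w_n(\xi)=\sum_{i,\pm}\big(\psi(\xi\pm k_i)-\psi(R_n(\xi\pm k_i))\big),$$
so $v-v_0\in\mathcal J$. Set
$$M_n(P)=\sum_i\int\psi(R_n(\xi-k_i))\,dS_P .$$
Then $e_{w_n}=M_0-M_n$, and $M_n$ decreases to $M_\infty=\sum_iS_P(\{k_i\})$.

We claim that every equilibrium state with $(T,\mu)\in\Theta$ and $T>0$ satisfies
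$$M_n(P)-M_{n+1}(P)\le C\,2^{-(1-4s)n}.\tag{16}$$
It suffices to treat large $n$.

**The trial state.** Let $L=2^{n^2-n}$. Let $\Delta$ be a fundamental parallelepiped of $\Gamma$ dilated by $L$, and let $\Delta'$ be $\Delta$ with a boundary layer of width $1$ removed. Define the bounded random vector $Z\in\mathbb C^d$ by
$$Z_i=|\Delta|^{-1}\sum_{y\in\omega\cap\Delta'}\chi_{k_i}(y).$$
For $|q|\le C/R_n$ we have $|\widehat{1_{\Delta'}}(q)|/|\Delta|\ge1-C/L-CL/R_n$. Therefore
$$\mathbb E|Z|^2\ge M_n(P)-C2^{-n}.\tag{17}$$

Partition the range of $Z$ into at most $CL^{2d}$ sets of diameter at most $1/L$. Choose one set $b$ at random, with probability $P(Z\in b)$. Fill the cells $\Delta'+Lz$, $z\in\Gamma$, with independent copies of $\omega\cap\Delta'$, all conditioned on $Z\in b$. Leave the boundary layers empty and apply a uniform translation. Call the resulting state $P'$.

**Entropy.** Averaged over $b$, the conditioning increases the relative entropy of a cell by the entropy of $b$, which is at most $C\log L$. The empty layer costs $O(L^{d-1})$. Hence
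$$I(P')\le I(P)+C(\log L)/L.$$

**Short scales.** The contents of one cell $\Delta'$ have the same law under both states. Suppose $|u(x)|\le CR^{-d}(1+|x|/R)^{-d-2}$ with $R\ge1$. The pairs with one point in $\Delta$, but not both in $\Delta'$, contribute at most $CRL^{d-1}$ to the energy. Thus $|e_u(P')-e_u(P)|\le CR/L$.

In particular, $\rho$, $e_{v_0}$ and $M_0$ change by $O(1/L)$, and $e_{w_j}$ changes by $O(R_j/L)$.

**Long scales.** Since $k_i\cdot Lz\in\mathbb Z$, the law of large numbers gives
$$M_\infty(P')=\sum_bP(Z\in b)\,\big|\mathbb E[Z\mid Z\in b]\big|^2\ge\mathbb E|Z|^2-L^{-2}.$$
Together with (17), this gives, for $j\ge n$,
$$e_{w_j}(P')-e_{w_j}(P)\le M_j(P)-M_n(P)+C2^{-n}.$$

**Conclusion.** Insert these estimates in $F_v(P')\ge F_v(P)$. Since $R_{n-1}/L=2^{1-n}$, we obtain
$$\sum_{j\ge n}\lambda_j\big(M_n(P)-M_j(P)\big)\le\frac CL\Big(\log L+\sum_{j<n}\lambda_jR_j\Big)+C\lambda_n2^{-n}\le C\lambda_{n-1}2^{-n}.$$
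All terms on the left are nonnegative. Keeping only $j=n+1$ and using $\lambda_{n-1}/\lambda_{n+1}=2^{4sn}$ proves (16).

Summing (16) gives $M_\infty(P)\ge M_n(P)-C2^{-(1-4s)n}$. By Lemma 6, equilibrium states converge to $P_\Gamma$ as $(T,\mu)\to(0,\rho_0)$. Hence $\rho(P)\to\rho_0$, and $M_n(P)\to d\rho_0^2$ for each fixed $n$.

Given $\varepsilon>0$, choose first $n$ large and then $T_0$ small. This gives $M_\infty(P)\ge d\rho_0^2-\varepsilon$ and $|\rho(P)-\rho_0|\le\varepsilon$. For ergodic $P$, each $S_P(\{k_i\})$ is at most $\rho(P)^2$, so each is at least $\rho_0^2-C\varepsilon$. Lemmas 4 and 5 complete the proof. ∎

## References

[AJJ] M. Aizenman, S. Jansen, P. Jung, Symmetry breaking in quasi-1D Coulomb systems, *Ann. Henri Poincaré* 11 (2010).

[BHW] A. Barg, Q. He, G. Wang, A general framework for crystallization in maximal hard-core models, arXiv:2610.11042.

[BL] X. Blanc, M. Lewin, The crystallization conjecture: a review, *EMS Surv. Math. Sci.* 2 (2015).

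[BLRW] L. Bowen, R. Lyons, C. Radin, P. Winkler, Fluid-solid transition in a hard-core system, *Phys. Rev. Lett.* 96 (2006).

[BrL] H. J. Brascamp, E. H. Lieb, Some inequalities for Gaussian measures and the long-range order of the one-dimensional plasma, in *Functional Integration and its Applications* (1975).

[CS] J. H. Conway, N. J. A. Sloane, *Sphere Packings, Lattices and Groups*, Springer.

[DD] D. Dereudre, R. Digneaux, Rigidity of one-dimensional point processes via optimal transport, arXiv:2510.17257.

[Dy] F. J. Dyson, Existence of a phase-transition in a one-dimensional Ising ferromagnet, *Comm. Math. Phys.* 12 (1969).

[FP] J. Fröhlich, C. Pfister, On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems, *Comm. Math. Phys.* 81 (1981).

[FT] L. Flatley, F. Theil, Face-centered cubic crystallization of atomistic configurations, *Arch. Ration. Mech. Anal.* 218 (2015).

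[Ge] H.-O. Georgii, Large deviations and the equivalence of ensembles for Gibbsian particle systems with superstable interaction, *Probab. Theory Related Fields* 99 (1994).

[GT] A. Giuliani, F. Theil, Long range order in atomistic models for solids, *J. Eur. Math. Soc.* 24 (2022).

[GZ] H.-O. Georgii, H. Zessin, Large deviations and the maximum entropy principle for marked point random fields, *Probab. Theory Related Fields* 96 (1993).

[Is] R. B. Israel, Existence of phase transitions for long-range interactions, *Comm. Math. Phys.* 43 (1975).

[KK] A. Komech, E. Kopylova, On stability of ground states for finite crystals in the Schrödinger–Poisson model, arXiv (2018).

[Ku] H. Kunz, The one-dimensional classical electron gas, *Ann. Phys.* 85 (1974).

[LR] O. E. Lanford, D. Ruelle, Observables at infinity and states with short range correlations in statistical mechanics, *Comm. Math. Phys.* 13 (1969).

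[MS] C. B. Muratov, T. M. Simon, Wigner crystallization in the plane, arXiv:2612.00414.

[OA] OpenAI, *A continuum temperature singularity for a radial pair potential* and *A radial continuum phase transition with algebraic decay*, preprints (2026), github.com/openai/math.

[Ri] T. Richthammer, Translation-invariance of two-dimensional Gibbsian point processes, *Comm. Math. Phys.* 274 (2007).

[Ru] D. Ruelle, *Statistical Mechanics: Rigorous Results*, Benjamin (1969).

[Su] A. Sütő, Crystalline ground states for classical particles, *Phys. Rev. Lett.* 95 (2005).

[Ta] L. Tartar, H-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations, *Proc. Roy. Soc. Edinburgh A* 115 (1990).

[Th] F. Theil, A proof of crystallization in two dimensions, *Comm. Math. Phys.* 262 (2006).
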